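\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\def\CA{{\mathcal A}}
\def\CD{{\mathcal D}}
\def\CE{{\mathcal E}}
\def\CG{{\mathcal G}}
\def\CK{{\mathcal K}}
\def\CL{{\mathcal L}}
\def\CO{{\mathcal O}}
\def\CP{{\mathcal P}}
\def\CU{{\mathcal U}}
\def\bA{{\mathbb A}}
\def\bF{{\mathbb F}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\Spec{\operatorname{Spec}}
\def\Res{\operatorname{Res}}
\def\rk{\operatorname{rk}}
\def\dv{\operatorname{div}}
\def\spe{\operatorname{sp}}
\def\sm{{\mathrm{sm}}}
\def\iso{\buildrel\sim\over\rightarrow}
\newcommand{\stmt}[2]{\bigbreak\noindent\textbf{#1.} {\itshape #2}\bigbreak}

\begin{document}

\title{$\varepsilon$-Lines for \'Etale Sheaves on Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

\subsection{} Let $X$ be a smooth projective curve over a field $k$ of
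characteristic $p>0$, $F$ an $\ell$-adic complex on $X$, and $\nu$ a non-zero
rational 1-form. For finite $k$, the action of Frobenius on the line
$\det R\Gamma(X_{\bar k},F)$ gives the constant in the functional equation of the
$L$-function of $F$. By Laumon's theorem \cite{L2}, this constant is the product of
the local constants of Langlands and Deligne \cite{D}. That is an identity between
numbers.

For complex curves there is a finer picture, due to Deligne and Beilinson \cite{B}.
The determinant of de Rham or Betti cohomology is itself a tensor product of local
lines. These lines vary continuously as the zeros and poles of $\nu$ collide, and
they obey a short list of constraints (\cite{B} 5.1), on which the construction of
local periods rests. In \cite{B} 0.6(ii) Beilinson proposed that \'etale sheaves
have a theory of the same kind, which lifts the classical constants in virtual
rank 0. We prove that this is so for odd $p$. For $p=2$ it is so in virtual rank 0,
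and it fails for the constant sheaf.

\subsection{} Fix a prime $\ell\ne p$, a finite commutative local
$\bZ_\ell$-algebra $\Lambda$, and a non-trivial character
$\psi:\bF_p\to\Lambda^\times$. Base schemes $S$ are noetherian over $\bF_p$. A
{\it curve} $X/S$ is smooth and quasi-projective of pure relative dimension 1, and a
{\it form} is a relative 1-form. A {\it complex} is a constructible complex of
$\Lambda$-modules of finite Tor-dimension; it is {\it lisse} if it is locally
constant. A {\it line} is a $\bZ$-graded lisse $\Lambda$-module, free of rank 1;
lines commute by the Koszul rule. ULA stands for ``universally locally acyclic''.

A {\it datum} $(X/S,Z,F,\nu)$ consists of a curve, a closed subset $Z\subset X$
finite over $S$, a complex $F$ which is ULA over $S$ and lisse on $X\setminus Z$,
and a nowhere vanishing form $\nu$ on $X\setminus Z$. The {\it rank} of $F$ is the
Euler characteristic of its stalks on $X\setminus Z$.

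\stmt{Theorem}{{\rm(a)} Let $p$ be odd, or let $p=2$ and admit only complexes of
rank 0. To every datum one can attach a line $\CE(F,\nu)_Z$ on $S$, with the
following constraints.

{\rm(i)} The line is functorial for isomorphisms of data and commutes with any base
change. It is unchanged if $X$ is replaced by an \'etale neighborhood of $Z$, or if
$Z$ is enlarged. If $Z=\sqcup Z_i$, then $\CE(F,\nu)_Z\iso\otimes\,\CE(F,\nu)_{Z_i}$.

{\rm(ii)} A finite filtration on $F$ by complexes of the same kind yields an
isomorphism $\CE(F,\nu)_Z\iso\otimes\,\CE(\mathrm{gr}_iF,\nu)_Z$.

{\rm(iii)} If $\pi:X'\to X$ is finite and is \'etale over $X\setminus Z$, then
$\CE(\pi_*F,\nu)_Z\iso\CE(F,\pi^*\nu)_{\pi^{-1}Z}$.

{\rm(iv)} If $q:X\to S$ is proper, there is an isomorphism
$\eta:\CE(F,\nu)_Z\iso\det Rq_*F$.

The constraints are transitive, symmetric, and compatible with one another and with
passage to quotients of $\Lambda$.

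{\rm(b)} Passing to the limit, take for $\Lambda$ the ring of integers of a finite
extension of $\bQ_\ell$. Let $S$ be the spectrum of a finite field, $x$ a rational
point, and $F$ of rank 0. Then geometric Frobenius acts on $\CE=\CE(F,\nu)_x$ by
$(-1)^{\deg\CE}\varepsilon(X_{(x)},F\otimes\bQ,\nu)^{-1}$, where $\varepsilon$ is the
classical local constant, normalized as in \cite{L2} 3.1.5.

{\rm(c)} If $p=2$ and $-1\neq1$ in $\Lambda$, then no rule with properties
{\rm(i)} and {\rm(iv)} exists for $F=\Lambda$.}

\subsection{} {\it Remarks.} (i) For fixed $F$ and varying $\nu$, constraint (i) is
the factorization structure of \cite{B} 1.5. As required there, $\CE$ depends only
on a finite jet of $\nu$, of order controlled by $\det F$ (see 3.5).

(ii) For varying $F$, constraint (i) is stronger than its model \cite{B} 5.1(i),
since the singular points of $F$ are allowed to collide. For example, let $Z$ be a
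relative divisor and $F$ the extension by zero of a local system on $X\setminus Z$.
By \cite{L1}, $F$ is ULA as soon as the sum, over the points of a geometric fiber
of $Z$, of the rank plus the Swan conductor is locally constant on $S$.

(iii) For $F=\Lambda$ the line is a constant twist of the orientation line of the
residue form of $\nu$ (see 1.6, 2.5). It has the quadratic monodromy predicted in
the footnote to \cite{B} 0.6(ii).

\subsection{} Deligne treated sheaves of rank 1, and later tame sheaves, by means of
symmetric powers of $X$; see \cite{OR}. Laumon's stationary phase method \cite{L2}
decomposes $\det R\Gamma$ once a map $f:X\to\bP^1$ is chosen, so it concerns exact
forms together with a primitive. Yasuda \cite{Y1}, \cite{Y2} and Guignard \cite{G}
defined local $\varepsilon$-factors for arbitrary $\nu$ over any perfect field, as
characters of its Galois group, and proved the product formula for these characters.
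Takeuchi proved a continuity theorem for them \cite{T1} and related them to
discriminants of residue forms \cite{T2}. These results describe the isomorphism
classes of the lines. The content of 0.2(a) is that the lines and all the
isomorphisms between them can be chosen coherently, with no auxiliary function or
coordinate, over an arbitrary base.

\subsection{} We start from Laumon's lines, put in families by Deligne's theory of
vanishing cycles over a general base. Two things have to be proved.

First, the line attached to a local coordinate should depend only on its
differential. The space of coordinates is affine, so in characteristic $p$ it carries
many local systems. We therefore let critical points of the function run into the
singularities of $F$. The space of choices then becomes, up to codimension 2 and
scaling, a projective space, and the dependence disappears. This argument is purely
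local. It adapts the proof that lines on the space of rational sections are constant
(\cite{BD} 4.3.13, \cite{B} 1.4).

Second, maps to $\bP^1$ of different degrees should give the same $\eta$. For this
we contract all the singularities of a complex on $\bP^1$ to one point, as in
Verdier's specialization. It is here that the strong form of constraint (i) is used.

\subsection{} Factorization lines are discussed in \S1 and Laumon's lines in \S2. The
$\varepsilon$-lines are constructed in \S3, the product formula is proved in \S4,
and parts (b), (c) of the theorem in \S5.

{\it What is not proved.} The theorem gives no new identity between local constants
over a finite field. We do not classify all theories that satisfy (i)--(iv), as is
done over $\mathbb C$ in \cite{B} 5.4; ours is singled out by the normalization in
3.1. The larger problems of \cite{B} 0.6, on higher dimension and on motives, are not
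settled here.

\section{Factorization lines}

\subsection{} Derived categories are taken in their $\infty$-categorical form, so
that the determinant of a lisse complex is multiplicative for finite filtrations.
Since $\Lambda$ is local, graded $\Lambda$-lines form the 1-truncation of the ring
spectrum $K(\Lambda)$. Besides $\otimes$, which is the addition, they therefore carry
a biadditive product $*$, with
$$\det(V\otimes W)=\det V*\det W.$$
An automorphism $x\in\Lambda^\times$ of $b$ acts on $a*b$ by $x^{\deg a}$. If
$\deg a=0$, then $a*b=a^{\otimes\deg b}$ canonically. We write $1_r$ for the line
$(\det\Lambda)^{\otimes r}$.

Write $\Lambda^\times=A_p\times A'$, where $A_p$ is a cyclic $p$-group and $A'$ has
order prime to $p$. A line is given by its degree, an $A_p$-torsor, and an
$A'$-torsor. We call the two torsors its {\it wild} and {\it tame parts}.

\subsection{}
\stmt{Lemma}{Let $W\to S$ be smooth.

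{\rm(a)} Suppose the geometric fibers are non-empty and connected. Then pull-back of
lines is fully faithful, and a line on $W$ which is constant on every geometric fiber
comes from $S$.

{\rm(b)} If an open $W^o\subset W$ is dense in every fiber, then restriction of lines
to $W^o$ is fully faithful.}

{\it Proof.} Let $W'\to W$ be a $\Lambda^\times$-torsor. \'Etale locally on $S$,
every component of a geometric fiber of $W'/S$ meets a section of $W'/S$. The union
of the components of fibers that meet a given section is open (EGA IV 15.6.5); call
it a sheet.

In (a), full faithfulness holds because $W\to S$ is universally open with connected
fibers. If $W'$ is trivial on the geometric fibers, then every sheet maps
isomorphically to $W$, which gives the second claim. In (b), a section of $W'$ over
$W^o$ extends on each fiber, by normality. The union of the images of these
extensions is a union of sheets. So it is open, and it maps isomorphically to $W$.
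\hfill$\square$

\subsection{} Fix a curve $X/S$ and a closed $Z\subset X$ finite over $S$. A
{\it cluster} over an $S$-scheme $S'$ is a pair $(Y,\nu)$. Here $Y\subset X_{S'}$ is
closed and finite over $S'$, and $\nu$ is a nowhere vanishing form on $V\setminus Y$,
for some open $V\supset Y$ with $V\cap Z_{S'}\subset Y$. The divisor of $\nu$ on $V$
is a relative Cartier divisor supported on $Y$. \'Etale locally on $S'$ we may, and
when convenient will, enlarge $Y$ and shrink $V$ so that $V$ is affine and $Y$ is the
support of a principal relative divisor.

A {\it factorization line} $\CA$ on $(X,Z)$ assigns to each cluster a line
$\CA(\nu)_Y$ on $S'$. It comes with transitive identifications for base change, for
shrinking $V$, and for enlarging $Y$ inside $V$, and with compatible associative and
symmetric isomorphisms $\CA(\nu)_{\sqcup Y_i}\iso\otimes\,\CA(\nu)_{Y_i}$.

Replacing $\nu$ by a function $f\in\CO(V)$ such that $f:V\to\bA^1_{S'}$ is \'etale
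off $Y$, we get the notion of a factorization line {\it on functions}. Every $\CA$
yields such a line $d^*\CA$, namely $f\mapsto\CA(df)_Y$.

\subsection{} \'Etale locally on $S$ there is a {\it coordinate} $t$ on an affine
neighborhood of $Z$, i.e., a function \'etale over $\bA^1_S$. A function near $Z$ is
{\it non-degenerate} if it does not vanish identically on the germ of a fiber at any
point of $Z$. A {\it meromorphic germ} along $Z$ is a form that can be written,
locally on $S$, as $(u/w)dt$ with $u,w$ non-degenerate.

\stmt{Lemma}{Suppose that a line $\CD(\nu)$ on $S'$ is attached to every meromorphic
germ along $Z_{S'}$, compatibly with base change. Then there is a unique transitive
system of isomorphisms $\CD(\nu_1)\iso\CD(\nu_2)$ compatible with base change.}

{\it Proof.} We may assume that $S'=S$ and $\nu_i=(u_i/w_i)dt$. Take a free
$\CO_S$-module $M$ of finite rank, with a linear map to the functions near $Z$ whose
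image contains $1,t,u_i,w_i$. Let $P$ be the locus of those points $(u:w)$ of the
projective space of $M\oplus M$ for which $u$ and $w$ are non-degenerate. It is open,
because $Z$ is finite over $S$. Its complement has codimension $\ge2$ in every fiber,
because $1$ and $t$ are linearly independent on every germ. By purity, the geometric
fibers of $P/S$ are simply connected. So the line $\CD((u/w)dt)$ on $P$ comes from
$S$, by 1.2(a), and its restrictions to any two sections are identified.

If two sections give the same form, then this form is constant on the pencil that
joins them, so the identification is the identity. Enlarging $M$, we see that the
isomorphisms do not depend on the choices and are transitive. They are unique since
$P/S$ has connected fibers. \hfill$\square$

\medskip

The lemma applies to any factorization line $\CD$ whose restriction to
$X\setminus Z$ is trivialized. Indeed, the zero loci of $u$ and $w$ are quasi-finite
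near $Z$. So, \'etale locally on the base, a meromorphic germ $\nu$ defines a cluster
$(Y,\nu)$ with $Y\supset Z$. Two choices of $Y$ differ by enlargements and by
components disjoint from $Z$. Hence $\CD(\nu):=\CD(\nu)_Y$ depends only on the germ.
By the lemma, {\it it is canonically independent of $\nu$.}

\subsection{} {\it Local symbols.} Let $Y\subset V$ be as in 1.3, with $S'=S$. Let
$L$ be a line of degree 0 on $V^o:=V\setminus Y$, and $g\in\CO^\times(V^o)$. We
recall the line $\langle L,g\rangle_Y$ of degree 0 on $S$.

For the tame part, let $n$ be the order of $A'$. Multiply by the Kummer class of $g$
in $R\Gamma(V^o,\bZ/n(1))[1]$, then apply the boundary map and the trace:
$$R\Gamma(V^o,A')[1]\to R\Gamma(V^o,A'(1))[2]\to R\Gamma_Y(V,A'(1))[3]\to
R\Gamma(S,A')[1].$$

For the wild part, write $A_p=\bZ/p^m$. On an affine scheme, $A_p$-torsors are
described by the complex $\mathrm{Fr}-1:W_m\to W_m$ of Witt vectors. The Artin--Hasse
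exponential makes $W_m(R)$ a functorial direct summand of
$1+\tau R[\tau]/\tau^N$, where $N=p^{m-1}+1$. Let $\{\,\cdot\,,g\}_Y$ be the
Contou-Carr\`ere symbol along $Y$ over the base $S[\tau]/\tau^N$, defined as a
commutator in the determinant central extension (see \cite{BBE} 3.3). Composing it
with the inclusion and the projection, we get an additive map
$W_m(V^o)\to W_m(S)$. This map commutes with $\mathrm{Fr}$: the symbol commutes with
base change by the Frobenius of $S$, and it satisfies the projection formula for the
relative Frobenius of $V$, whose norm takes $g$ to its Frobenius twist. So we get a
functor on $A_p$-torsors.

The symbol is bimultiplicative and \'etale local. It commutes with base change and
with enlarging $Y$, and it takes disjoint unions to tensor products. We normalize the
two signs so that
\begin{equation}
\langle L,g\rangle_Y=L^{\otimes\deg\dv(g)}\quad\text{if $L$ comes from $S$.}
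\end{equation}
If $g$ comes from $S$, then the wild part of $\langle L,g\rangle_Y$ is trivial, since
a unit congruent to 1 modulo $\tau$ has degree 0.

Over a finite field our two constructions are the Hilbert symbol and the
Schmid--Witt symbol. So Frobenius acts on $\langle L,g\rangle_x$ by the value at $g$
of the character attached to $L$ by local class field theory.

\subsection{} {\it The orientation line.} Let $p$ be odd. For a cluster $(Y,\nu)$
over $S$ put $D=-\dv(\nu)$. Choose an invertible ideal $I\subset\CO\cap\CO(-D)$ that
defines a relative divisor supported on $Y$, and put $I^\perp=I^{-1}(-D)$. The pairing
$\Res_Y(ab\nu)$ makes $I^\perp/I$ an orthogonal vector bundle on $S$, of rank
$2\rk(\CO/I)-\deg D$. Consider the $\mu_2$-torsor of sections of $\det(I^\perp/I)$
with Gram determinant $(-1)^{\rk(\CO/I)}$.

This torsor does not depend on $I$. Indeed, for $I_1\subset I$ choose a basis $x_j$
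of $I/I_1$ and the dual basis $x_j^*$ of $I_1^\perp/I^\perp$. Exterior multiplication
by $\wedge_j(x_j\wedge x_j^*)$ is a transitive identification of the determinants,
and it multiplies the Gram determinant by $(-1)^{\rk(I/I_1)}$.

Let $o(\nu)_Y$ be the $\Lambda$-line associated with this torsor, placed in degree
$\deg D$. A disjoint union of clusters gives an orthogonal sum, and
$\rk(I^\perp/I)\equiv\deg D$ modulo 2. So the Koszul signs match, and $o$ is a
factorization line on $(X,\emptyset)$. It is the \'etale counterpart of the lines in
\cite{B} 1.8 and 2.9.

\section{The $\varepsilon$-lines of functions}

This section puts Laumon's construction in families.

\subsection{} Let $s$ be the coordinate on $\bP^1$. For strictly local $S$, let $B$ be
the strict localization of $\bP^1_S$ at the point $\infty$ of the closed fiber, and
put $U=B\setminus\infty_S$. The next lemma is the rank 1 case of the Katz--Gabber
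extension \cite{K}, over a base.

\stmt{Lemma}{Restriction to $U$ is an equivalence from $A_p$-torsors on $\bA^1_S$ to
$A_p$-torsors on $U$, and from $A'$-torsors on $\bG_{m\,S}$ to $A'$-torsors on $U$.}

{\it Proof.} We have $\CO(U)=\CO(S)[s]\oplus s^{-1}\CO(B)$. Both summands are stable
under Frobenius, and $\mathrm{Fr}-1$ is bijective on the second by Hensel's lemma. So
$R\Gamma(\bA^1_S,\bZ/p)\iso R\Gamma(U,\bZ/p)$, and the first claim follows by
d\'evissage. For $n$ prime to $p$, relative purity shows that the cohomology of
$\bZ/n$ on each of $\bG_{m\,S}$ and $U$ is freely generated by 1 and the Kummer class
of $s$. \hfill$\square$

\medskip

For a line $N$ on $U$, extend its two parts by the lemma. Let $\spe(N)$ be the line
on $S$ of the same degree whose wild part is the fiber at $s=0$ and whose tame part is
the fiber at $s=1$. The functor $\spe$ is symmetric monoidal and commutes with base
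change. Tame torsors on $\bA^1_S$ are constant, so
\begin{equation}
\spe(N|_U)=N|_{s=0}\quad\text{for a line $N$ on $\bA^1_S$.}
\end{equation}

For arbitrary $S$ the role of $U$ is played by the oriented product of topoi
$\CU=\infty_S\overleftarrow\times_{\bP^1_S}\bA^1_S$. The stalks of direct images under
$\CU\to S$ are the cohomology groups of the schemes $U$. So the lemma holds for
$\CU$, and $\spe$ takes lines on $\CU$ to lines on $S$. We describe the constructions
below by their stalks, i.e., for strictly local $S$.

\subsection{} We use the following theorem of Deligne (\cite{O} 6.1, \cite{S} 2.8).
Let $g:W\to T$ be a morphism of finite type of noetherian schemes, and $\CK$ a complex
on $W$ which is ULA outside a closed subset $\Sigma$ quasi-finite over $T$. Then the
complexes of nearby and vanishing cycles $R\Psi_g\CK$, $R\Phi_g\CK$ are constructible
of finite Tor-dimension, and they commute with any base change. Let $w$ be a geometric
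point of $W$ over $b$, and let $b\leftarrow b'\leftarrow b''$ be specializations.
Then there is a distinguished triangle
\begin{equation}
R\Psi_{w\leftarrow b'}\to R\Psi_{w\leftarrow b''}\to
\textstyle\bigoplus_{w'}R\Phi_{w'\leftarrow b''},
\end{equation}
where $w'$ runs over the points of $\Sigma$ over $b'$ that specialize to $w$. If $g$
is proper, the cone of $(Rg_*\CK)_b\to(Rg_*\CK)_{b'}$ is the sum of the
$R\Phi_{w\leftarrow b'}$, $w\in\Sigma_b$.

Let $(X/S,Z,F)$ be as in 0.2, and let $f\in\CO(X)$ be \'etale off $Z$. Let $L_\psi$
be the Artin--Schreier sheaf. Let $\CK$ be the extension by zero of
$F\otimes L_\psi(-sf)$ from $X\times\bA^1$ to $X\times\bP^1$. It is ULA over
$\bP^1_S$ outside $Z\times\infty$. For finite $s$ this is our assumption on $F$, and
on $(X\setminus Z)\times\infty$ it follows from \cite{L2} 1.3.1.2.

Let $\Phi(F,f)$ be the sum of the nearby cycles of $\CK$ at the points $(z,\infty)$,
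where $z$ runs over the closed fiber of $Z$. We view it as a complex on $U$. By
(2.2.1), it is lisse. As $\CK$ vanishes on $s=\infty$, the same triangle shows that it
commutes with all base changes, including passage to a generization, when a point $z$
may split into several. For general $S$ it is thus a lisse complex on $\CU$. Set
\begin{equation}
\CL(F,f)_Z:=\spe\det\Phi(F,f).
\end{equation}
Applying this to every cluster, we get a factorization line $\CL(F)$ on functions.

\subsection{} The following properties are immediate.

(a) $\CL(F)$ is \'etale local and multiplicative in $F$. For finite $\pi$ as in
0.2(iii), one has $\CL(\pi_*F,f)=\CL(F,f\pi)$.

(b) For $c\in\CO(S)$ one has $\CL(F,f+c)=\CL(F,f)$, by (2.1.1) applied to
$L_\psi(-sc)$.

(c) If $F=i_*V$, where $i$ is a section and $V$ is lisse on $S$, then
$\CL(F,f)=\det V$, for the same reason.

(d) The wild part of the line $\CL(F,\lambda f)$ on $\bG_{m\,S}$, with coordinate
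$\lambda$, comes from $S$. Indeed, $\Phi(F,\lambda f)$ is the pull-back of $\Phi(F,f)$
by $s\mapsto\lambda s$, and this map fixes $s=0$.

(e) The degree of $\CL(\Lambda,f)$ is $-\deg\dv(df)$. This follows from the formula
for the rank of the local Fourier transform (\cite{L2} 2.4.3) and the
conductor--discriminant formula.

\subsection{} For a lisse complex $V$ on $S$ put $\CP(V)=\det V\otimes\det V(-1)$.
Let $G$ be a complex on $\bP^1_S$, with coordinate $t$. Suppose it is ULA over $S$ and
lisse outside a subset $Z\subset\bA^1_S$ finite over $S$.

\stmt{Proposition}{There is an isomorphism
$\CL(G,t)_Z\otimes\CP(G_\infty)\iso\det R\Gamma(\bP^1,G)$, multiplicative in $G$ and
compatible with base change.}

{\it Proof.} Let $K$ be the direct image to the $s$-line of $G\otimes L_\psi(-st)$,
extended by zero to $\bP^1\times\bP^1_S$. For $G=\Lambda$, the complex $K$ is
$\Lambda(-1)[-2]$ supported at $s=0$. By 2.2, this computes the vanishing cycles of
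the extension by zero of $L_\psi(-st)$ along $t=\infty$. They are zero for $s\ne0$.
At $s=0$ they form the constant complex $\Lambda(-1)[-1]$ on the punctured strict
localization $U_0$.

For general $G$, the vanishing cycles along $t=\infty$ are obtained from these by
tensoring with $G_\infty$. So $K$ is lisse on $\bG_{m\,S}$, its restriction to $U$ is
$\Phi(G,t)$, and on $U_0$ there is a triangle
$$R\Gamma_c(\bA^1,G)\to K\to G_\infty(-1)[-1]$$
with constant outer terms. Therefore $\det K$ extends from $\bG_{m\,S}$ to a line on
$\bA^1_S$, whose fiber at 0 is $\det R\Gamma(\bP^1,G)\otimes\CP(G_\infty)^{-1}$. Now
apply (2.1.1). \hfill$\square$

\subsection{} {\it Lisse complexes.} Suppose first that $p$ is odd. Put
$$\CG(\nu)=o(\nu)\otimes N^{\otimes-\deg\dv(\nu)}.$$
Here $N$ is the line of degree 0 on $\Spec\bF_p$ defined by the requirement
$\CL(\Lambda,y^2)_0=\CG(2y\,dy)_0$ on $\bA^1$.

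\stmt{Lemma}{This identification extends canonically to an isomorphism
$\CL(\Lambda)\iso d^*\CG$ of factorization lines on functions, compatible with
\'etale maps.}

{\it Proof.} Near a non-degenerate critical point one has $f=c+y^2$ \'etale locally,
and $y$ is unique up to sign. The involution $y\mapsto-y$ acts by $-1$ on
$o(2y\,dy)$. It also acts by $-1$ on $\Phi(\Lambda,y^2)$. Indeed, this complex of
rank $-1$ is obtained by extension of scalars from $\bZ_\ell[\mu_p]$, and after
inverting $\ell$ its invariants form the complex $\Phi$ of a coordinate, which is zero.
With 2.3(b), this defines the isomorphism for all $f$ with non-degenerate critical
points.

For arbitrary $f$, take a coordinate $t$ and consider $f+at+bt^2$ over a neighborhood
of the zero section of $\bA^2_S$. For a given point of $X$ there is exactly one pair
$(a,b)$ for which it is a degenerate critical point. So the locus of pairs with only
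non-degenerate critical points is open and dense in every fiber. By 1.2(b) the
isomorphism extends from this locus, and we restrict it to $a=b=0$. Perturbing by two
coordinates at once shows that the result does not depend on $t$. The compatibilities
follow from the uniqueness in 1.2(b). \hfill$\square$

\medskip

Let $F$ be lisse on $X$. Over a strictly local base, $F$ is constant near each
component of a cluster $Y$. Put
\begin{equation}
\CE^{\sm}(F,\nu)_Y=\textstyle\bigotimes_y\,\det F_y*\CG(\nu)_y,
\end{equation}
where $y$ runs over the components. As $*$ is biadditive, this is a factorization
line, multiplicative in $F$. Since $\Phi(F,f)_y=F_y\otimes\Phi(\Lambda,f)_y$, the
lemma gives a multiplicative isomorphism
\begin{equation}
\theta^{\sm}:\CL(F)\iso d^*\CE^{\sm}(F).
\end{equation}

If $F$ has rank 0, then $\det F_y*b$ depends only on $\deg b$. In that case we read
the factors of (2.5.1) as $(\det F_y)^{\otimes-\deg_y\dv(\nu)}$, and (2.5.2) follows
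from 2.3(e). This makes sense for $p=2$ as well. {\it From now on, until 5.2, all
complexes have rank 0 if $p=2$.}

\section{The $\varepsilon$-lines of forms}

\subsection{} Let $(X/S,Z,F)$ be as in 0.2.

\stmt{Theorem-construction}{There is a factorization line $\CE(F)$ on $(X,Z)$,
together with isomorphisms
$$\alpha:\CE(F)|_{X\setminus Z}\iso\CE^{\sm}(F|_{X\setminus Z}),\qquad
\theta:\CL(F)\iso d^*\CE(F),$$
such that $\alpha\theta=\theta^{\sm}$ on $X\setminus Z$. The triple
$(\CE(F),\alpha,\theta)$ is unique up to a unique isomorphism.}

In view of the uniqueness, the problem is \'etale local on $S$ and concerns only a
neighborhood of $Z$. So we may assume that $X$ has a coordinate $t$.

\subsection{} The rank $r$ of $F$ extends to a locally constant function on $X$. On
$X\setminus Z$ write $\det F=L\otimes1_r$, with $L$ of degree 0. Define a
factorization line by
\begin{equation}
\CE_t(\nu)_Y=\CL(F,t)_Y\otimes\langle L,\nu/dt\rangle_Y^{-1}\otimes(1_r*\CG(\nu))_Y.
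\end{equation}
For $p=2$ the last factor is omitted.

If $Y$ is disjoint from $Z$, the first factor is trivial. By (1.5.1) and the
biadditivity of $*$, the other two give $\CE^{\sm}(F,\nu)_Y$. This is $\alpha$. For
$\nu=dt$ the last two factors are trivial, which gives $\theta$ for $f=t$.

\subsection{} Consider the ratio $\CD=\CL(F)\otimes(d^*\CE_t)^{-1}$. It is a
factorization line on functions, and $\theta^{\sm}$ trivializes it on $X\setminus Z$.
As in 1.4, it therefore defines a line $\CD(f)$ for every germ $f$ along $Z$ such that
$df/dt$ is non-degenerate. Notice that $f$ may have critical points on $Z$.

\stmt{Proposition}{There is a unique transitive system of isomorphisms
$\CD(f_1)\iso\CD(f_2)$ compatible with base change.}

{\it Proof.} Take a free $\CO_S$-module $M$ of finite rank, with a linear map to the
functions near $Z$ whose image contains $t$, $t^{p+1}$, $f_1$, $f_2$. We view $M$ as
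an affine space over $S$. Let $M^o\subset M$ be the open locus where $df/dt$ is
non-degenerate. The functions $1$ and $t^p$ are linearly independent on every germ, so
the complement of $M^o$ has codimension $\ge2$ in every fiber. We claim that the line
$\CD$ on $M^o$ comes from $S$. By 1.2(a), we may assume that $S$ is the spectrum of an
algebraically closed field.

The tame part of $\CD$ extends to $M$ by purity, so it is constant.

The wild part is constant on every orbit $\{\lambda f\}$ of $\bG_m$. For $\CL(F)$ this
is 2.3(d). In (3.2.1), the first factor does not depend on $f$. The second is
multiplied by $\langle L,\lambda\rangle^{-1}$, whose wild part is trivial by 1.5. The
third varies by a $\mu_2$-torsor, and it is present only for odd $p$. By 1.2(a), the
wild part descends to $M^o/\bG_m$. This is the complement of a subset of codimension
$\ge2$ in a projective space, so it is simply connected. The claim follows.

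The rest of the argument is the same as in 1.4. \hfill$\square$

\subsection{} {\it Proof of the theorem in 3.1.} By 3.3, the trivialization of
$\CD(t)$ extends uniquely to a trivialization of all the $\CD(f)$. We apply this after
every base change and to every open and closed part of $Z$. By uniqueness, the
trivializations are compatible with disjoint unions. So they define $\theta$, and
$(\CE_t,\alpha,\theta)$ is a triple as required.

Given two triples, the isomorphisms $\alpha$ trivialize their ratio on
$X\setminus Z$, and the isomorphisms $\theta$ trivialize it at $(Z,dt)$. By 1.4 these
extend to a unique trivialization of the ratio. It agrees with the one given by the
$\theta$'s at every $df$. Indeed, their quotient is a locally constant function on
$M^o$, equal to 1 at $t$, and $M^o/S$ has connected fibers. \hfill$\square$

\medskip

For a datum $(X/S,Z,F,\nu)$, let $\CE(F,\nu)_Z$ be the value of $\CE(F)$ on the
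cluster $(Z,\nu)$. The constraints (i)--(iii) of 0.2 now come from the uniqueness of
the triple.

(i) The property of being a triple is preserved by base change and by enlarging $Z$.
The three factors of (3.2.1) are \'etale local, and hence so is $\theta$.

(ii) The line $\otimes\,\CE(\mathrm{gr}_iF)$, with the products of the $\alpha$'s and
of the $\theta$'s, is a triple for $F$.

(iii) Consider the factorization line $(Y,\nu)\mapsto\CE(F,\pi^*\nu)_{\pi^{-1}Y}$ on
$(X,Z)$. On $X\setminus Z$ the covering $\pi$ splits \'etale locally, so the line is
identified there with $\CE^{\sm}(\pi_*F)$. On functions it is identified with
$\CL(\pi_*F)$ by 2.3(a). So it is a triple for $\pi_*F$.

Every diagram that expresses transitivity, symmetry, or compatibility of these
constraints consists of isomorphisms of triples. Hence it commutes. The construction
also commutes with passage to quotients of $\Lambda$.

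{\it Example.} If $F=i_*V$ is supported on a section, then $\CE(F,\nu)=\det V$ for
all $\nu$, and $\theta$ is the identification of 2.3(c).

\subsection{} {\it Finite jets.} Let $T$ be a relative effective divisor with support
$Z$, such that on every geometric fiber the conductor of $L$ is at most $T$. Let
$(Y,\nu)$ be a cluster. Let $g$ be an invertible function near $Y$ which equals 1 on
$T$ and on $Y_{\mathrm{red}}$. Then there is a canonical identification
$\CE(F,g\nu)_Y=\CE(F,\nu)_Y$.

To see this, put $g_a=1+a(g-1)$ and consider the line $\CE(F,g_a\nu)_Y$ on $\bA^1_S$.
On a geometric fiber its tame part is constant. Its wild part varies as
$\langle L,g_a\rangle^{-1}$, which is trivial because $T$ is a modulus for $L$ (see
\cite{Se}). By 1.2(a) the line comes from $S$, and we compare $a=0$ with $a=1$. The
same argument on $\bA^2_S$ gives transitivity. Thus $\CE(F)$ is a factorization line
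on the space $\mathfrak D^\diamond(X,T;\omega)$ of \cite{B} 1.1.

\section{The product formula}

\subsection{} Let $q:X\to S$ be proper. Working \'etale locally on $S$, enlarge $Z$ so
that it meets every component of every fiber. A meromorphic germ $\nu$ along $Z$ is
then a form on $X$ which is invertible outside a subset $Y\supset Z$ finite over the
base. By the lemma in 1.4, the lines $\CE(F,\nu)_Y$ for all $\nu$ are canonically
identified. Denote this line by $\CE(F)(X)$. By the uniqueness in that lemma, the
identifications are compatible with (i)--(iii).

We call a finite morphism $f:X\to\bP^1_S$ {\it admissible} for $F$ if $f$ is \'etale
and $F$ is lisse along $f^{-1}(\infty)$. Such morphisms exist \'etale locally on $S$,
by Riemann--Roch.

\subsection{} For a lisse complex $V$ on $S$ we have
$$\CE^{\sm}(V,dt)_\infty=\det V*\CG(dt)_\infty,\qquad\CP(V)=\det V*\CP(\Lambda).$$
Both $\CG(dt)_\infty$ and $\CP(\Lambda)$ have degree 2. For $p=2$, where $V$ has rank
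0, the two displayed lines are therefore canonically identified. For odd $p$, suppose
for the moment that $S$ is over $\bar\bF_p$. We choose an isomorphism
$\kappa:\CG(dt)_\infty\iso\CP(\Lambda)$ over $\bar\bF_p$ and use it to identify them.

For $G$ as in 2.4 we get
$$\eta(G):\CE(G)(\bP^1)=\CE(G,dt)_Z\otimes\CE(G,dt)_\infty\iso
\CL(G,t)_Z\otimes\CP(G_\infty)\iso\det R\Gamma(\bP^1,G).$$
For admissible $f$, let $\eta(F,f)$ be the composition
\begin{equation}
\CE(F)(X)\iso\CE(f_*F)(\bP^1)\xrightarrow{\eta(f_*F)}\det Rq_*F.
\end{equation}
It is multiplicative in $F$ and commutes with base change. If $\pi$ is finite and
$f\pi$ is admissible for $F$, then
\begin{equation}
\eta(F,f\pi)=\eta(\pi_*F,f).
\end{equation}

\stmt{Proposition}{For odd $p$ there is a unique $\kappa$ such that $\eta(F,f)$ never
depends on $f$. For $p=2$, the isomorphism $\eta(F,f)$ does not depend on $f$.}

The proof is given in 4.3 and 4.4. Equality of isomorphisms of lines can be checked on
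stalks, so we work over an algebraically closed field $k$.

\subsection{} Let $G$ be a complex on $\bP^1_k$, lisse at $\infty$. The admissible
maps $h:\bP^1\to\bP^1$ of degree $m$ form an irreducible variety. So $\eta(G,h)$
depends only on $m$. Put
$$c_m(G)=\eta(G,h)/\eta(G,t)\in\Lambda^\times.$$
This scalar is multiplicative in $G$. It is constant in connected ULA families for
which $t$ and $h$ stay admissible, since it is the ratio of two isomorphisms of lines.

\stmt{Lemma}{One has $c_m(G)=c_m(\Lambda)^{\rk G}$ for odd $p$, and $c_m(G)=1$ for
$p=2$.}

{\it Proof.} We use the following theorem (\cite{HS} 4.1 and 3.7). Over a valuation
ring with algebraically closed fraction field, every complex on the generic fiber
extends uniquely to a ULA complex. Moreover, ULA complexes and their isomorphisms over
a filtered colimit of rings descend to a finite level.

Let $R$ be the henselization of $k[e]$ at 0. Apply the theorem to the pull-back of $G$
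by $t\mapsto t/e$, over the normalization of $R$ in an algebraic closure of its
fraction field. We get a trait $S$, finite over $\Spec R$, and a ULA complex
$\tilde G$ on $\bP^1_S$ whose generic fiber is this pull-back.

Let $Z$ be the union of the section $t=0$ and of the sections $t=eb$, where $b$ runs
over the singular points of $G$. Outside $Z$ the map $t/e$ is regular and takes values
in the lisse locus of $G$. By uniqueness, $\tilde G$ is the pull-back of $G$ there,
after a further finite extension of $S$. On the closed fiber, $t/e$ sends
$\bP^1\setminus0$ to $\infty$. So the special fiber $\tilde G_0$ is the constant
complex $G_\infty$ outside 0.

Choose $h$ of degree $m$ over $k$, with simple poles and with $h(0)\ne\infty$. Then
$t$ and $h$ are admissible for $\tilde G$, and so $c_m(G)=c_m(\tilde G_0)$. By the
example in 3.4, $c_m$ equals 1 on complexes supported at a point. Hence
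$c_m(G)=c_m(G_\infty)$.

For odd $p$ this is $c_m(\Lambda)^{\rk G}$. For $p=2$ it is 1, because the
Grothendieck group of perfect $\Lambda$-complexes of rank 0 injects into
$K_0(\Lambda)=\bZ$ \cite{Th}, and so vanishes. \hfill$\square$

\subsection{} Let $p$ be odd, and write $c_m=c_m(\Lambda)$. Multiplying $\kappa$ by
$x$ multiplies $\eta(\Lambda,h)$ by $x^m$, hence $c_m$ by $x^{m-1}$. So there is a
unique $\kappa$ with $c_2=1$; we fix it. The direct image of $\Lambda$ under a map of
degree $n$ has rank $n$. So (4.2.2) and 4.3 give $c_{mn}=c_nc_m^n$ (compare \cite{B}
5.13). Thus $c_2c_m^2=c_{2m}=c_mc_2^m$, and $c_m=1$ for all $m$.

In every characteristic we now have $c_m(G)=1$ for all $G$. Let $f,f'$ be admissible
for a complex $F$ on $X$. By multiplicativity we may assume that $X$ is connected, of
genus $g$. For a general $h$ of any degree, $hf$ is admissible, and
$$\eta(F,hf)=\eta(f_*F,h)=\eta(f_*F,t)=\eta(F,f).$$
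So we may assume that $f$ and $f'$ have the same degree $n>2g$. The admissible maps of
degree $n$ form an open subset of a vector bundle over an open subset of
$\mathrm{Sym}^nX$, which parametrizes their polar divisors. This variety is
irreducible, so $\eta(F,f)=\eta(F,f')$. \hfill$\square$

\subsection{} Being unique, $\kappa$ is Galois invariant, hence defined over $\bF_p$.
So (4.2.1) makes sense for every $S$. By the proposition, the isomorphisms $\eta(F,f)$,
defined \'etale locally on $S$, glue to
$$\eta:\CE(F)(X)\iso\det Rq_*F.$$
It is compatible with constraints (i) and (ii) because each $\eta(F,f)$ is. For (iii),
apply (4.2.2) to an $f$ whose poles avoid $Z$. This completes the proof of 0.2(a).

\section{Finite fields and characteristic 2}

\subsection{} {\it Proof of 0.2(b).} For a line $\CA$ over a finite field, let
$e(\CA)$ be the inverse of the product of $(-1)^{\deg\CA}$ and the eigenvalue of
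geometric Frobenius. Let $t$ be a local parameter at $x$, and write
$\varepsilon(F,\nu)$ for the classical constant. We first show that
\begin{equation}
e(\CL(F,t)_x)=\varepsilon(F,dt)
\end{equation}
for $F$ of any rank. Both sides are multiplicative, and they agree for $F$ supported
at $x$, by 2.3(c). So let $F$ be the extension by zero of a local system $V$.

In this case $\Phi(F,t)[1]$ is the pull-back of Laumon's local Fourier transform
$\hat V$ by $s\mapsto-s$. By \cite{L2} 3.5.1.1, $\varepsilon(F,dt)$ equals
$(-1)^{\rk\hat V}$ times the value at $1/s$ of the character attached to $\det\hat V$.
Extend the two parts of $\det\hat V$ as in 2.1. Apply global reciprocity to the
function $s$ for the wild part, and to the function $s+1$ for the tame part. It shows
that the value at $1/s$ is the product of the Frobenius eigenvalue of the wild part at
$s=0$ and that of the tame part at $s=-1$. After the substitution $s\mapsto-s$, this is
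the eigenvalue on $\spe$. So (5.1.1) holds.

Now let $F$ have rank 0, and let $\nu=g\,dt$. Let $\chi$ be the character attached to
$\det F$. By (3.2.1) and 1.5,
$$e(\CE(F,\nu)_x)=\chi(g)\,\varepsilon(F,dt).$$
This equals $\varepsilon(F,\nu)$ by \cite{L2} 3.1.5.5. \hfill$\square$

\subsection{} {\it Proof of 0.2(c).} Suppose such a rule exists, and work on $\bP^1$
over $\bar\bF_2$. Degrees of lines are locally constant in families. So the degree of
$\CE(\Lambda,\nu)_x$ depends only on the order of $\nu$ at $x$. The families
$t^m(t-a)^ndt$ show that it is additive in this order. Since $\bP^1$ has Euler
characteristic 2, property (iv) shows that it equals minus the order. In particular,
the line at a simple zero is odd.

Take $S=\bA^1$ with coordinate $a$, and $X=\bA^1_S$. Let $\nu=t(t+a)dt$, and let $Z$
be its zero locus. As $p=2$, the map $\sigma:t\mapsto t+a$ is an involution of this
datum. It acts on $\CE(\Lambda,\nu)_Z$ by a scalar which does not depend on $a$. For
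$a=0$ the involution is the identity, so the scalar is 1. For $a\ne0$ the line is the
tensor product of two odd lines, which $\sigma$ exchanges, so the scalar is $-1$. This
is a contradiction. \hfill$\square$

\bigskip

{\bf Notation.} $*$, $1_r$, $A_p$, $A'$ 1.1; $\langle L,g\rangle$ 1.5; $o(\nu)$ 1.6;
$U$, $\spe$ 2.1; $\Phi$, $\CL$ 2.2; $\CP$ 2.4; $\CG$, $\CE^{\sm}$, $\theta^{\sm}$ 2.5;
$\CE(F)$, $\alpha$, $\theta$ 3.1; $\CE(F)(X)$ 4.1; $\kappa$, $\eta(F,f)$ 4.2; $c_m$
4.3.

\begin{thebibliography}{BBE}

\bibitem[B]{B} A.~Beilinson, {\em $\CE$-factors for the period determinants of
curves}, Motives and algebraic cycles, Fields Inst.~Commun., vol.~56, AMS, 2009.

\bibitem[BBE]{BBE} A.~Beilinson, S.~Bloch, H.~Esnault, {\em $\CE$-factors for
Gau\ss-Manin determinants}, Moscow Math.~J. \textbf{2} (2002), 477--532.

\bibitem[BD]{BD} A.~Beilinson, V.~Drinfeld, {\em Chiral algebras}, AMS Colloquium
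Publications, vol.~51, 2004.

\bibitem[D]{D} P.~Deligne, {\em Les constantes des \'equations fonctionnelles des
fonctions $L$}, Lecture Notes in Math., vol.~349, Springer, 1973, pp.~501--597.

\bibitem[G]{G} Q.~Guignard, {\em Geometric local epsilon factors}, arXiv:1902.06523.

\bibitem[HS]{HS} D.~Hansen, P.~Scholze, {\em Relative perversity},
Comm.~Amer.~Math.~Soc. \textbf{3} (2023), 631--668.

\bibitem[K]{K} N.~Katz, {\em Local-to-global extensions of representations of
fundamental groups}, Ann.~Inst.~Fourier \textbf{36} (1986), no.~4, 69--106.

\bibitem[L1]{L1} G.~Laumon, {\em Semi-continuit\'e du conducteur de Swan (d'apr\`es
P.~Deligne)}, Ast\'erisque \textbf{82--83} (1981), 173--219.

\bibitem[L2]{L2} G.~Laumon, {\em Transformation de Fourier, constantes d'\'equations
fonctionnelles et conjecture de Weil}, Publ.~Math.~IHES \textbf{65} (1987), 131--210.

\bibitem[O]{O} F.~Orgogozo, {\em Modifications et cycles proches sur une base
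g\'en\'erale}, Int.~Math.~Res.~Not. (2006).

\bibitem[OR]{OR} F.~Orgogozo, J.~Riou, {\em Cycle caract\'eristique sur une puissance
sym\'etrique d'une courbe et d\'eterminant de la cohomologie \'etale},
arXiv:2312.07776.

\bibitem[S]{S} T.~Saito, {\em The characteristic cycle and the singular support of a
constructible sheaf}, Invent.~Math. \textbf{207} (2017), 597--695.

\bibitem[Se]{Se} J.-P.~Serre, {\em Groupes alg\'ebriques et corps de classes},
Hermann, Paris, 1959.

\bibitem[T1]{T1} D.~Takeuchi, {\em On continuity of local epsilon factors of
$\ell$-adic sheaves}, preprint (2020).

\bibitem[T2]{T2} D.~Takeuchi, {\em Symmetric bilinear forms and local epsilon factors
of isolated singularities in positive characteristic}, preprint (2020).

\bibitem[Th]{Th} R.~Thomason, {\em The classification of triangulated subcategories},
Compositio Math. \textbf{105} (1997), 1--27.

\bibitem[Y1]{Y1} S.~Yasuda, {\em Local $\varepsilon_0$-characters in torsion rings},
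J.~Th\'eor.~Nombres Bordeaux \textbf{19} (2007), 763--797.

\bibitem[Y2]{Y2} S.~Yasuda, {\em The product formula for local constants in torsion
rings}, J.~Math.~Sci.~Univ.~Tokyo \textbf{16} (2009), 199--230.

\end{thebibliography}
\end{document}
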